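\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\wP}{\widetilde{P}}
\newcommand{\wF}{\widetilde{\Phi}}
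\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spann}{span}

\begin{document}
\title{Soliton resolution for FPU lattices near the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider FPU lattices whose potential differs from the Toda potential by a small
term that vanishes to a sufficiently high, fixed order at the equilibrium.
We prove that every solution in a given ball of the energy space splits, as
$t\to\infty$, into finitely or infinitely many solitary waves and a remainder
that tends to zero uniformly on the whole lattice. The solution need not be small,
localized or close to a multi-soliton.

The proof rests on an interaction virial identity whose length scale is adapted to
the solution. Its positivity follows from a dispersive estimate for the Toda lattice
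that is uniform on bounded sets of $l^2$. The error caused by the loss of
integrability is controlled by a stability theorem for long trains of solitary
waves of equal size.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the long time behavior of general finite energy
solutions of the Fermi--Pasta--Ulam (FPU) chain
$$\ddot q(t,n)=V'(q(t,n+1)-q(t,n))-V'(q(t,n)-q(t,n-1)),\qquad (t,n)\in\R\times\Z.$$
Put $b_n=-\dot q(n)$ and $r_n=q(n+1)-q(n)$, and merge them into one function on
$\frac12\Z$ by $u(n)=b_n$ and $u(n+\frac12)=r_n$. The equation becomes
\begin{equation}\label{eq:FPU}
\frac{du}{dt}=JH'(u),\qquad Jf(x)=f(x-\tfrac12)-f(x+\tfrac12),\qquad
H(u)=\sum_{x\in\frac12\Z}h_x(u),
\end{equation}
where $h_n=\frac12b_n^2$ and $h_{n+1/2}=V(r_n)$. The Toda lattice is the case
$V=V_0:=e^r-1-r$, and we write $H_0$ for its Hamiltonian.

Since the experiments of Fermi, Pasta and Ulam \cite{FPU} and of Zabusky and Kruskal
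\cite{ZK}, a disturbance of such a chain has been expected to break up into solitary
waves and dispersing radiation. For the Toda lattice with localized data, the
asymptotics has been computed by inverse scattering (Kamvissis \cite{Ka},
Kr\"uger and Teschl \cite{KT}; see \cite{LYZ} for recent work).
For other potentials, solitary waves were constructed by Friesecke and Wattis
\cite{FW}. Friesecke and Pego \cite{FP} proved that the small ones are asymptotically
stable in weighted spaces. Mizumachi proved stability in the energy space, first for
one solitary wave \cite{Mi1} and then for an ordered train of $N$ well separated
small ones \cite{Mi2}. These theorems start close to the final state, and they do
not show that the radiation decays in the sound cone $|n|\le t$, where it
travels. For general data, Bilman and Nenciu \cite{BN} observed the emergence of
solitary waves in perturbed Toda lattices numerically.

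Our aim is to prove soliton resolution on the whole lattice for a class of
potentials that need not be integrable. We assume that $V=V_0+W$, where
\begin{equation}\label{eq:H1}
W\in C^\infty(\R;\R),\qquad |W^{(i)}(r)|\le\eps|r|^{p-i}\quad
\text{for $0\le i\le8$ and $r\in\R$.}\tag{H1}
\end{equation}
For $\ka\ne0$, let $c(\ka)=\sinh\ka/|\ka|$ and $\lambda(\ka)=2\sgn\ka\cosh\ka$.
With $y=x-\xi$, the Toda soliton of speed $c(\ka)$ centered at $\xi$ is
$$S^0_{\ka,\xi}(x)=\begin{cases}
\sgn\ka\,\sinh^2\ka\,\sech\ka(y+\frac12)\sech\ka(y-\frac12)&\text{if $x\in\Z$,}\\
\log(1+\sinh^2\ka\,\sech^2\ka y)&\text{if $x\in\Z+\frac12$.}\end{cases}$$
We show in Appendix \ref{sec:waves} that this family persists.
\begin{itemize}
\item[(P1)] Let $p$ be large, let $\ka_*>0$ and let $\eps$ be small. For
$0<|\ka|\le\ka_*$, \eqref{eq:FPU} has a solitary wave $S_{\ka,\xi+c(\ka)t}$ with
even profiles such that for $i+j\le3$,
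$$|\pd_\xi^i\pd_\ka^j(S_{\ka,\xi}-S^0_{\ka,\xi})(x)|\le C\eps|\ka|^p
\begin{cases}e^{-2|\ka||x-\xi|}&\text{if $j=0$,}\\
e^{-\frac74|\ka||x-\xi|}&\text{if $j\ge1$.}\end{cases}$$
\end{itemize}

The main result is the following.
\begin{theorem}\label{thm:1}
There exists an integer $p$ with the following property. For every $E>0$ there is
an $\eps>0$ such that if $V$ satisfies \eqref{eq:H1} and $u(t)$ is a solution of
\eqref{eq:FPU} with $\|u(0)\|_{l^2}\le E$, then there exist
$N\in\{0,1,\dots,\infty\}$, nonzero numbers $\ka_j$ and $C^1$-functions $x_j(t)$
$(1\le j<N+1)$ with $|\ka_1|\ge|\ka_2|\ge\cdots$, $\sum_j|\ka_j|^3<\infty$ and
\begin{gather}
\label{eq:param}
\lim_{t\to\infty}\dot x_j(t)=c(\ka_j),\qquad
\lim_{t\to\infty}|x_i(t)-x_j(t)|=\infty\quad(i\ne j),\\
\label{eq:res}
\lim_{k\to\infty}\limsup_{t\to\infty}\|v_k(t)\|_{l^\infty}=0,\qquad
v_k(t):=u(t)-\sum_{j\le\min(k,N)}S_{\ka_j,x_j(t)}.
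\end{gather}
For every $c>1$ and every sufficiently large $k$,
\begin{equation}\label{eq:cone}
\lim_{t\to\infty}\|v_k(t)\|_{l^2(|x|\ge ct)}=0.
\end{equation}

Furthermore, let $\delta>0$ be small. For all $t\ge0$ outside a set of measure at
most $C(E)\delta^{-p}$, $u(t)$ lies within $\delta$ in $l^\infty$ of a finite sum
$\sum S_{\ka'_j,\xi_j}$ such that $e^{-|\ka'_j||\xi_i-\xi_j|}\le\delta$ for $i\ne j$.
\end{theorem}

\begin{remark}
If $V$ is smooth and $V(r)-V_0(r)=O(r^{p+1})$ as $r\to0$, we can achieve \eqref{eq:H1} by
cutting $W$ off near $0$. Hence Theorem \ref{thm:1} applies to all solutions of small
energy for any such $V$, for instance for the polynomial chain
$V(r)=\sum_{k=2}^pr^k/k!$. Even this case is not a perturbation of the linear
problem, because data of arbitrarily small energy can contain any number of
solitary waves on any number of scales.
\end{remark}
\begin{remark}
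Some condition on the Taylor coefficients of $V$ is necessary. If
$V''(0)V''''(0)>2V'''(0)^2$, the chain has arbitrarily small breathers (James
\cite{Ja}) and \eqref{eq:res} is false. Our $p$ is independent of $E$, but it is
very large and we do not compute it. In particular, the $\alpha$-FPU chain is not
covered. We do not claim that the limiting speeds are distinct.
\end{remark}

Soliton resolution for general data is known for several integrable equations (see
e.g.\ \cite{GGM}) and for wave equations with symmetry \cite{DKM,JL}.
Deift and Zhou \cite{DZ} proved that the asymptotics of the defocusing cubic NLS
survives a small perturbation of higher order. Their data are localized and their
equation has no solitons. Theorem \ref{thm:1} is a result of this kind in the energy
space and in the presence of solitons. Two difficulties arise. The perturbation does
not decay along a solitary wave, so it is not integrable in time. Moreover,
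$l^2$ data have no rate of decay: radiation may refocus, and solitary waves may
collide, at arbitrarily late times.

We therefore count these events instead of locating them. We pair the energy with the
third integral $P$ of the Toda lattice in an interaction virial functional, in the
manner of \cite{CKSTT,PV} for NLS and \cite{Ta,Do} for gKdV. The functional is
bounded, and it increases when parts of the solution with different velocities pass
each other. At a length scale $\ell$, this monotonicity has an error
$O(\ell^{-1-2\beta})$ per unit time, with a small $\beta>0$. We let $\ell$ grow with
the distance in time to the nearest event, so that each event costs less than it gains.

The quantity $P$ is not conserved by \eqref{eq:FPU}. After a normal form correction,
its derivative is quadratic in the distance from the solitary waves. Between the
events, nearby solitary waves have almost equal speeds, and we bound this distance
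by a stability theorem for such trains. Here we use the comparison with Toda solitons
of Hoffman and Wayne \cite{HW}, the linearized B\"acklund transformation of Mizumachi
and Pego \cite{MP}, monotonicity of partial energies as in \cite{MMT,Mi2}, and the
repulsion between waves of equal size, which was studied for gKdV in \cite{Mi0}.
All constants depend polynomially on the size of the waves, so that a large $p$
allows us to sum over all sizes.

The positivity of the virial identity comes from the following estimate.
It is related in spirit to Remling's theorem on reflectionless limits \cite{Re}.
What matters for us is that it has a power rate which is uniform on bounded sets of $l^2$.
\begin{theorem}\label{thm:toda}
For every $A\ge2$ there exists an $\alpha_0>0$ satisfying the following.
Let $u(t)$ be a solution of the Toda lattice with $\|u(0)\|_{l^2}\le E$, and let
$0<\alpha\le\alpha_0$, $T\ge1$ and $\delta=T^{-\alpha}$. Then for all $t\in[0,T]$
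outside a set of measure at most $C(A,\alpha,E)\delta T$, and for every $x$ with
$|u(t,x)|\ge\delta$, there exist $\ka$ and $\xi$ such that
$$|u(t,x')-S^0_{\ka,\xi}(x')|\le\delta^A\quad\text{for }
|x'-x|\le A|\ka|^{-1}\log(1/\delta).$$
\end{theorem}

The paper is arranged as follows. In Section \ref{sec:decomp}, we define the
solitary waves contained in an arbitrary state and deduce from Theorem
\ref{thm:toda} that they describe the solution at most times. Section
\ref{sec:virial} contains the virial identities. In Section \ref{sec:proof}, we prove
Theorem \ref{thm:1} assuming the stability of trains of equal waves, which is proved
in Section \ref{sec:train}. Section \ref{sec:toda} treats the Toda lattice and is
independent of the rest. The appendices contain a linear estimate and the proof of (P1).

We close with some notation. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the
inner product and the norm of $l^2(\frac12\Z)$, and we put
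$\Lambda f(x)=f(x+\frac12)+f(x-\frac12)$ and $w_n=e^{r_n}-1$. The energy
$\sh(\ka)=H(S_{\ka,\xi})$ satisfies $\sh\simeq|\ka|^3$ and $\sh'\simeq\ka|\ka|$.
Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $E$ and $p$.
The letter $m$ denotes various \emph{absolute} exponents, that is, exponents independent of
$E$, $p$ and $V$. We write
$$a\lesssim_sb\quad\text{or}\quad a=O_s(b)\qquad\text{if}\quad|a|\lesssim|s|^{-m}b.$$
The absolute constants $B$, $A$, $\beta$, $K$ and $p$ are chosen in this order,
no exponent $m$ depends on $K$, and $\eps$ is chosen last. The sublevel sets of $H_0$ are
bounded and $|H-H_0|\lesssim\eps$ on them. Thus the solution is global, all states
below lie in a ball of $l^2$ determined by $E$, and $V''\simeq1$ on their range.
We fix $\ka_*$ so large that the amplitude of $S^0_{\ka_*/4,0}$ is much larger than
$\sup_t\|u(t)\|_{l^\infty}$. The reflection $(r,b)(x)\mapsto(r,-b)(-x)$ preserves
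\eqref{eq:FPU} and changes the sign of $\ka$.

\section{Decomposition of the solution}
\label{sec:decomp}
Let
$$d(u;\ka,\xi)=\|e^{-|\ka||\cdot-\xi|}(u-S_{\ka,\xi})\|,\qquad d_*(\ka)=c_0|\ka|^B.$$
We call $(\ka,\xi)$ a \emph{wave of $u$} of \emph{size} $|\ka|$ if
$d(u;\ka,\xi)<d_*(\ka)$ and
\begin{equation}\label{eq:orth}
\la u-S_{\ka,\xi},H'(S_{\ka,\xi})\ra=\la u-S_{\ka,\xi},\pd_\xi S_{\ka,\xi}\ra=0.
\end{equation}
We denote the waves of $u$ by $(\ka_j,\xi_j)$ and put $S_j=S_{\ka_j,\xi_j}$ and
$d_j=d(u;\ka_j,\xi_j)$.

For a solution $u(t)$ and a $C^1$-curve $U(t)$, let $Y(U)=H(U)+\la H'(U),u-U\ra$.
Since $J^*=-J$,
\begin{equation}\label{eq:Y}
\begin{split}
\frac{d}{dt}Y(U)={}&-\la JH'(U),H'(u)-H'(U)-H''(U)(u-U)\ra\\
&+\la H''(U)(u-U),\dot U-JH'(U)\ra.
\end{split}
\end{equation}

\begin{lemma}\label{lem:waves}
If $B$ is large and $c_0$ is small, the following hold.
\begin{enumerate}
\item[(i)] If $d=d(u;\ka,\xi)\le d_*(\ka)^4$, then $u$ has a wave such that
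$|\ka_j-\ka|+|\xi_j-\xi|+d_j^2\lesssim_\ka d$.
\item[(ii)] If $i\ne j$ and $|\ka_j|\le|\ka_i|$, then
$e^{-|\ka_j||\xi_i-\xi_j|}\lesssim_{\ka_j}d_j$. Moreover $\sum_j|\ka_j|^3\lesssim1$, and
$$|u-S_j|+\sum_{i\ne j}|S_i|\le|S_j|/100\quad\text{on }|x-\xi_j|\le1.$$
\item[(iii)] Along a solution of \eqref{eq:FPU}, a wave continues uniquely as a
$C^1$-curve as long as $d_j<d_*(\ka_j)$. The function $d_j^2$ has Lipschitz constant
$O_{\ka_j}(1)$, and
\begin{equation}\label{eq:mod}
|\dot\ka_j|+|\dot\xi_j-c(\ka_j)|\lesssim_{\ka_j}
\sum_xe^{-\frac74|\ka_j||x-\xi_j|}|u-S_j|\lesssim_{\ka_j}d_j,\qquad
\Bigl|\frac{d}{dt}\sh(\ka_j)\Bigr|\lesssim_{\ka_j}d_j^2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
At $u=S_{\ka,\xi}$, the Jacobian of \eqref{eq:orth} in $(\ka,\xi)$ is triangular with
diagonal entries $-\sh'(\ka)$ and $-\|\pd_\xi S\|^2$, so its inverse is $O_\ka(1)$.
Hence there is a radius $r(\ka)\simeq|\ka|^m$ such that if $d\le r(\ka)^2$, then
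\eqref{eq:orth} has exactly one solution within $r(\ka)$ of $(\ka,\xi)$, and this
solution lies within $O_\ka(d)$. Since $\sum e^{-|\ka||x-\xi|}(u-S)^2\lesssim d$, we
obtain (i). Differentiating \eqref{eq:orth} in $t$ gives the first part of
\eqref{eq:mod}. The second part follows from \eqref{eq:Y}, because $\sh(\ka_j)=Y(S_j)$.

A Toda soliton satisfies
$$\lambda(\ka)=b_n+\frac{w_n+w_{n-1}}{b_n},\qquad
\frac{w_n}{w_{n-1}}=\frac{\cosh^2\ka(n-\xi-\frac12)}{\cosh^2\ka(n-\xi+\frac12)}.$$
So if $|S_i-S_j|\le\eta$ on $|x-\xi_i|\le2$, the two pairs of parameters differ by
$O_{\ka_i}(\eta+\eps|\ka_i|^p)$ provided that this quantity is small. By the uniqueness above,
distinct waves must satisfy $|S_i-S_j|\gtrsim|\ka_i|^m$ at one of these sites.
There $|u-S_i|\lesssim d_*(\ka_i)$ is much smaller, and hence
$d_j\gtrsim|\ka_i|^me^{-|\ka_j||\xi_i-\xi_j|}$, with constants independent of $B$ and $c_0$.
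In particular, the intervals $|x-\xi_j|\le1+|\ka_j|^{-1}$ are disjoint. Each of them
contributes $\gtrsim|\ka_j|^3$ to $\|u\|^2$. Finally,
$|S_i|\lesssim c_0\min(|\ka_i|,|\ka_j|)^6$ on $|x-\xi_j|\le1$, and we sum this over $i$.
\end{proof}

Let $\vartheta_j=\vartheta(d_j^2/d_*(\ka_j)^2)$, where $\vartheta$ is a smooth cut-off
equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. We say that $S_j$
\emph{covers} $x$ if $\vartheta_j=1$ and $|u(x)-S_j(x)|\le\frac12|S_j(x)|$. Put
$$\varrho=\sup\{|u(x)|:\text{no wave covers $x$}\},\qquad
\cD=\varrho^K+\sum_j|\ka_j|^Kd_j^2.$$
The quantity $\cD$ is bounded, and our goal is to show that it is integrable in time.

\begin{lemma}\label{lem:rem}
Let $\cJ$ be a set of waves with $|\ka_j|\ge s/2$ and $d_j\le\eta\le1$, and let
$z=u-\sum_{j\in\cJ}S_j$. Then at every site,
$$|S_iS_j|\lesssim_s\eta^2\quad(i\ne j\in\cJ),\qquad
\min\Bigl(|z|,\sum_{j\in\cJ}|S_j|\Bigr)\lesssim_s\eta^{\frac12}.$$
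If $\cJ$ contains all waves with $|\ka_j|\ge s$ and $\vartheta_j=1$, then
$\|z\|_{l^\infty}\lesssim s^2+\varrho+O_s(\eta^{1/2})$.
\end{lemma}
\begin{proof}
Let $E_j=e^{-2|\ka_j||x-\xi_j|}$. Lemma \ref{lem:waves} (ii) gives
$E_iE_j\lesssim_s\eta^2$ and $\#\cJ\lesssim s^{-3}$. If $E_j\ge\eta$ for some $j$, then
$|u-S_j|\le\eta^{1/2}$ and $E_i\lesssim_s\eta$ for $i\ne j$, so that
$|z|\lesssim_s\eta^{1/2}$. Otherwise $\sum_\cJ|S_j|\lesssim_s\eta$. In that case
$z=u+O_s(\eta)$, and $x$ is uncovered, or covered by a wave of size less than $s$, or
covered by a wave in $\cJ$.
\end{proof}

Until the proof of Theorem \ref{thm:1}, we work under the bootstrap assumption
\begin{equation}\label{eq:boot}
\int_0^T\cD(t)dt\le\eps^{-\frac1{10}}.
\end{equation}
Let $A$ be a large absolute constant. We say that $u$ is \emph{$\delta$-resolved} if
$$d_j\le\delta^A\ \text{ whenever $|\ka_j|\ge\delta$},\qquad
\Bigl\|u-\sum_{|\ka_j|\ge\delta}S_j\Bigr\|_{l^\infty}\le\delta.$$
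\begin{lemma}\label{lem:most}
There exists an absolute $\beta>0$ such that if \eqref{eq:boot} holds and $\ell\ge1$,
then in any subinterval of $[0,T]$ of length at most $\ell$, the times at which
$u(t)$ is not $\ell^{-2\beta}$-resolved have measure $O(\ell^{1-2\beta})$.
\end{lemma}
To prove Lemma \ref{lem:most}, we need the following estimate, which will be proved in
Section \ref{sec:toda}.
\begin{lemma}\label{lem:lip}
Suppose that $\dot v=JH_0'(v)+f$ and $\|v(t)\|\lesssim1$. Let $v^0$ be the solution of
the Toda lattice with $v^0(0)=v(0)$. Then
$\|v(t)-v^0(t)\|_{l^\infty}\lesssim(1+|t|)^3\,|\int_0^t\|f\|_{l^\infty}|$.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:most}]
Take $A'$ much larger than $A$ and $B$. Let $\alpha\le1/A'$ be admissible in Theorem
\ref{thm:toda} for $A'$, and put
$$\tau=\ell^{1/300},\qquad\delta=\tau^{-\alpha/3}=:\ell^{-2\beta},\qquad s=\tau^{-1/K}.$$
We may assume that $\ell$ is large. Since $K$ is large, $s\ge2\delta$ and every factor
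$O_s(1)$ is at most $\tau$. We divide time into intervals $I$ of length $\tau$.
On most of them we will find a set $\cJ$ of waves such that
$v=u-\sum_\cJ S_j$ satisfies
\begin{equation}\label{eq:force}
\dot v=JH_0'(v)+f,\qquad\int_I\|f\|_{l^\infty}dt\lesssim\tau^{-5}.
\end{equation}
If $\tau\le\eps^{-1/10}$, we take $\cJ=\emptyset$.

Let $\tau>\eps^{-1/10}$. By \eqref{eq:boot}, we have $\int_I\cD\le\tau^{-100}$ except on
intervals of total length $\tau^{102}\le\ell^{1/2}$, which we discard. Let $\cJ$ consist of
the waves that satisfy $|\ka_j|\ge s$ and $\vartheta_j=1$ at some time in $I$. By Lemma
\ref{lem:waves} (iii), such a wave exists at least for a time $\tau^{-1}$. As long as it
exists with $|\ka_j|\ge s/2$, we have $\int d_j^2\lesssim\tau^{-99}$ and $d_j^2$ has
Lipschitz constant $\tau$. Therefore $d_j\lesssim\tau^{-24}$ and $\ka_j$ varies by
$O(\tau^{-22})$, so these bounds hold on all of $I$. Now
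$$f=J(H'-H_0')(v)+J\Bigl\{H'(u)-H'(v)-\sum_\cJ H'(S_j)\Bigr\}
-\sum_\cJ\bigl(\dot S_j-JH'(S_j)\bigr).$$
By Lemma \ref{lem:rem} and \eqref{eq:mod}, the last two terms are $O(\tau^{-11})$, and
$\|v\|_{l^\infty}\lesssim s^2+\varrho$. This gives \eqref{eq:force} if $p>3K$. We also
discard the times at which $\varrho>s^2$. Their measure in $I$ is at most $\tau^{-98}$.

In both cases, Lemma \ref{lem:lip} shows that $v$ stays within $O(\tau^{-2})$ of a Toda
solution on $I$. Apply Theorem \ref{thm:toda} to this solution, and let $t$ lie outside the
exceptional set, whose measure is $O(\delta^3\tau)$. Suppose $|v(t,x)|\ge2\delta^3$.
Then $v=S^0_{\ka,\xi}+O(\delta^{3A'})$ on the window given by the theorem. It follows that
$\delta^3\lesssim\ka^2\lesssim\|v\|_{l^\infty}$ and
$|x-\xi|\le3|\ka|^{-1}\log(1/\delta)$. Since $\eps\le\tau^{-10}$ or $|\ka|\lesssim s$,
(P1) allows us to replace $S^0$ by $S$. At each site $x'$ of the window, Lemma
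\ref{lem:rem} gives $u=v+O(\tau^{-11})$ or $v=O(\tau^{-11})$. In the latter case, and also
outside the window, $e^{-2|\ka||x'-\xi|}\lesssim\delta^{3A'-3}$.
Thus $d(u;\ka,\xi)\le\delta^{A'}$. By Lemma \ref{lem:waves} (i),
\begin{equation}\label{eq:found}
\text{$u(t)$ has a wave $i$ with $d_i\le\delta^A$ and $|S_i(x)-v(t,x)|\le\delta^4$.}
\end{equation}
Let $j\notin\cJ$ be a wave of size at least $\delta$, and take $x$ next to $\xi_j$. Lemma
\ref{lem:waves} (ii) shows that \eqref{eq:found} applies and that $i=j$. So
$d_j\le\delta^A$. By Lemma \ref{lem:rem}, $|u-\sum_{|\ka_j|\ge\delta}S_j|$ can now exceed
$\delta$ only at a site where $\sum_{|\ka_j|\ge\delta}|S_j|\le\delta^4$. At such a site
$|v|\ge\delta/2$, which contradicts \eqref{eq:found}.
\end{proof}

\section{Conservation laws and virial identities}
\label{sec:virial}
We start with the usual virial inequality (cf.\ \cite{Mi1}). If $\dot z=JH'(z)$ and
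$g=H'(z)$, then $\frac{d}{dt}h_x(z)=g(x)g(x-\frac12)-g(x)g(x+\frac12)$.
The weight $\psi=1+\tanh a(x-\xi(t))$ with $a>0$ satisfies
$\psi(x+\frac12)-\psi(x-\frac12)\le c(a)\psi'(x)$. Hence
\begin{equation}\label{eq:kato}
\frac{d}{dt}\sum_x\psi h_x(z)\le-\bigl\{\dot\xi-c(a)(1+C\|z\|_{l^\infty})\bigr\}
\sum_x\psi'h_x(z).
\end{equation}

Next we introduce the second density. For a weight $\chi$ and $g_0=H_0'(u)$, let
$$H[\chi]=\sum_x\chi(x)h_x(u),\qquad
P[\chi]=\frac13\sum_n\chi(n)b_n^3+\sum_x\chi(x+\tfrac14)g_0(x)g_0(x+\tfrac12).$$
The functional $P=P[1]$ is conserved by the Toda flow (see \eqref{eq:trace}). Therefore,
along \eqref{eq:FPU},
\begin{equation}\label{eq:local}
\begin{split}
\frac{d}{dt}H[\chi]&=\Phi_H[\chi']+O(\|\chi''\|_\infty),\\
\frac{d}{dt}P[\chi]&=\Phi_P[\chi']+\sum_{x\in\Z+\frac12}\chi(x)\Xi_x(u)+O(\|\chi''\|_\infty),
\end{split}
\end{equation}
where $\Xi_x(u)=-W'(u(x))(JP'(u))(x)$, and the fluxes $\Phi_H$ and $\Phi_P$ have smooth
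densities of finite range that vanish to second order at $u=0$. Taking $\chi=x$ and using
$[x,J]=\frac12\Lambda$, we see that the quadratic parts of $H[1]$, $P[1]$, $\Phi_H[1]$
and $\Phi_P[1]$ are
\begin{equation}\label{eq:quad}
\tfrac12\la u,u\ra,\qquad\tfrac12\la u,\Lambda u\ra,\qquad
\tfrac14\la u,\Lambda u\ra,\qquad\tfrac14\la u,\Lambda^2u\ra.
\end{equation}

The source $\Xi$ does not vanish on a solitary wave, and the fluxes of a solitary wave
oscillate in time. We remove both effects by a normal form. With $S=S_{\ka,\xi}$ and
$P_\ka=P-\lambda(\ka)H$, let
\begin{gather*}
G=P_\ka(S)+\la P_\ka'(S),u-S\ra+\int_0^\ka\sh(k)\lambda'(k)dk,\\
\varpi^H=H[\,\cdot-\xi\,]\big|_{u=S},\qquad\varpi^P=P[\,\cdot-\xi\,]\big|_{u=S}.
\end{gather*}
A subscript $j$ denotes the value at $(\ka_j,\xi_j)$. The Toda solitons satisfy
$P'(S^0)=\lambda(\ka)H_0'(S^0)$, that is,
\begin{equation}\label{eq:EL}
w_n+w_{n-1}=b_n(\lambda-b_n),\qquad(1+w_n)(b_n+b_{n+1})=\lambda w_n.
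\end{equation}
Thus $G\equiv0$ if $W=0$. By (P1), $G=O_\ka(\eps|\ka|^p)$ and
$P_\ka'(S)=O(\eps|\ka|^pe^{-2|\ka||x-\xi|})$. For a Toda soliton, $\varpi^H$ and
$\varpi^P$ are Riemann sums of mesh $|\ka|$ of Schwartz functions, and the corresponding
integrals vanish by symmetry. By the Poisson summation formula and (P1), $\varpi^H$,
$\varpi^P$ and their first derivatives are $O_\ka(|\ka|^p)$. We define
$$\wH[\chi]=H[\chi]-\sum_j\vartheta_j\varpi^H_j\chi'(\xi_j),\qquad
\wP[\chi]=P[\chi]-\sum_j\vartheta_j\{G_j\chi(\xi_j)+\varpi^P_j\chi'(\xi_j)\}.$$

\begin{lemma}\label{lem:laws}
There exist fluxes $\wF_H$ and $\wF_P$, which differ from $\Phi_H$ and $\Phi_P$ by
point masses of size $O(\ka_j^4)$ at the $\xi_j$, such that
$$\frac{d}{dt}\wH[\chi]=\wF_H[\chi']+O(\|\chi''\|_\infty),\qquad
\frac{d}{dt}\wP[\chi]=\wF_P[\chi']+O(\|\chi''\|_\infty+\eps\cD\|\chi\|_\infty).$$
\end{lemma}
\begin{proof}
Let $v_j=u-S_j$ and $\Xi_{j,x}=\Xi_x(S_j)+\la\Xi_x'(S_j),v_j\ra$. First we show that
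\begin{equation}\label{eq:src1}
\sum_x\Bigl|\Xi_x(u)-\sum_j\vartheta_j\Xi_{j,x}\Bigr|\lesssim\eps\cD.
\end{equation}
The $k$-th derivatives of $\Xi_x$ are $O(\eps|u(x)|^{p-1-k})$ for $k\le2$. Put
$$e_{j,x}=\eps|S_j(x)|^{p-3}\Bigl(\max_{|x'-x|\le1}v_j(x')^2+O_{\ka_j}(d_j^2)\Bigr),$$
so that $\sum_{j,x}e_{j,x}\lesssim\eps\cD$. If no wave covers $x$, then
$|\Xi_x(u)|\lesssim\eps\varrho^{p-3}u(x)^2$. Otherwise let $S_i$ be a wave of largest size
that covers $x$. Taylor's formula gives $|\Xi_x(u)-\Xi_{i,x}|\lesssim e_{i,x}$. In both
cases, each remaining $j$ satisfies $|\Xi_{j,x}|\lesssim e_{j,x}$ for one of three reasons.
Either $\vartheta_j\ne1$, and then $1\lesssim_{\ka_j}d_j^2$; or $|S_j(x)|\le2|v_j(x)|$; or
$S_j$ also covers $x$, and then $S_j(x)^2\lesssim|S_iS_j|\lesssim_{\ka_j}d_j^2$.
This proves \eqref{eq:src1}.

Next we use the identity $\la P_\ka'(u),JH'(u)\ra=\sum_x\Xi_x(u)$ and its derivative at
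$u=S_j$ in the direction $v_j$. They give
\begin{align*}
\dot G_j={}&\sum_x\Xi_{j,x}+\la P_{\ka_j}'(S_j),J(H'(u)-H'(S_j)-H''(S_j)v_j)\ra\\
&+\bigl\la\{\dot\ka_j\pd_\ka+(\dot\xi_j-c(\ka_j))\pd_\xi\}\bigl(P_\ka'(S)\bigr)_j,v_j\bigr\ra.
\end{align*}
The last two terms are $O_{\ka_j}(\eps|\ka_j|^pd_j^2)$ by (P1) and \eqref{eq:mod}. So is
$\dot\vartheta_jG_j$, because $d_j\ge d_*/2$ where $\dot\vartheta_j\ne0$. Hence the lemma
follows from \eqref{eq:local} and \eqref{eq:src1}, with the point masses
$$-\frac{d}{dt}(\vartheta_j\varpi_j^H)\qquad\text{and}\qquad
\vartheta_j\sum_x(x-\xi_j)\Xi_{j,x}-\vartheta_jG_j\dot\xi_j
-\frac{d}{dt}(\vartheta_j\varpi_j^P).\qedhere$$
\end{proof}

Let $\bar\lambda(\ka)=\sh(\ka)^{-1}\int_0^\ka\lambda\,d\sh$. On an exact solitary wave we have
$\wH[1]=\sh$, $\wP[1]=\bar\lambda\sh$, $\wH[x]=\xi\sh$ and $\wP[x]=\xi\bar\lambda\sh$.
Differentiating the last two in $t$, we obtain
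\begin{equation}\label{eq:solflux}
\wF_H[1]=c\,\sh,\qquad\wF_P[1]=c\bar\lambda\sh.
\end{equation}
Define the velocity $\mathsf v$ by $\mathsf v(\lambda)=\lambda/2$ for $|\lambda|\le2$ and
$\mathsf v(\bar\lambda(\ka))=c(\ka)$. Since
$\bar\lambda'=\sh'(\lambda-\bar\lambda)/\sh\simeq|\ka|\simeq c'$, the function $\mathsf v$
is continuous and $\mathsf v'\simeq1$.

The virial identity will show that, at a large scale, every part of the solution has a single
velocity. To make this precise, fix a small $\nu>0$ and a large $C_0=C_0(E)$, and consider two
conditions on an interval $\Delta$.
\begin{itemize}
\item[(A)] There exist $\ka$ and $\xi_1>\dots>\xi_N$ such that $\nu\le|\ka|\le\ka_*/2$,
$N|\ka|^3\le C_0$ and
$$e^{-|\ka|(\xi_j-\xi_{j+1})}\le\delta^2,\qquad
\Bigl\|u-\sum_jS_{\ka,\xi_j}\Bigr\|_{l^2(\Delta)}\le\delta.$$
\item[(B)] $\|u\|_{l^\infty(\Delta)}+\|(\Lambda-\lambda_0)u\|_{l^2(\Delta)}\le\nu$ for some
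real $\lambda_0$ with $|\lambda_0|\le\lambda(\ka_*)$.
\end{itemize}
Let $\delta_\nu(t,\ell)$ be the infimum of the $\delta\le1$ such that $u(t)$ satisfies (A) or
(B) on each interval of length $\ell$, and let it be $1$ if there is no such $\delta$.
It is nondecreasing in $\ell$.

\begin{lemma}\label{lem:virial}
Assume \eqref{eq:boot}. If $L(t)\ge1$ is Lipschitz and $|\dot L|\le2L^{-\beta}$, then
$$\int_0^T\delta_\nu(t,L(t))^2\frac{dt}{L(t)}\lesssim_\nu1+\int_0^TL(t)^{-1-2\beta}dt.$$
\end{lemma}
\begin{proof}
Fix an even $\chi\in C_0^\infty(-4,4)$ with $\chi=1$ on $[-3,3]$. Let
$\chi_y(x)=\chi(x/L-y)$ and $\omega_y(x)=x/L-y$, and let $a$ be the odd function with
$a'=\chi^2*\chi^2$. Define $\mathcal M(t)$ by applying $\wP$ in $x$ and $\wH$ in $x'$ to
$a((x-x')/L)$. Then $|\mathcal M|\lesssim1$, and by Lemma \ref{lem:laws},
\begin{gather*}
\dot{\mathcal M}=L^{-1}I_1-\dot LL^{-1}I_2+O(L^{-2}+\eps\cD),\\
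I_1=\int\bigl(\wF_P[\chi_y^2]\wH[\chi_y^2]-\wP[\chi_y^2]\wF_H[\chi_y^2]\bigr)dy,\quad
I_2=\int\bigl(\wP[\omega_y\chi_y^2]\wH[\chi_y^2]-\wP[\chi_y^2]\wH[\omega_y\chi_y^2]\bigr)dy.
\end{gather*}
Both integrals are always $O(1)$. Let $\delta=\ell^{-2\beta}$, where $\ell$ is the power of $2$ in
$(L/2,L]$. By Lemma \ref{lem:most}, the integral of $L^{-1}$ over the times at which $u(t)$ is
not $\delta$-resolved is $O(1+\int L^{-1-2\beta})$.

Suppose that $u(t)$ is $\delta$-resolved. In the rest of the proof, $j$ runs over the waves
of size at least $\delta$, and $z=u-\sum_jS_j$. Let $(X,X_0)$ be one of $(\wH,1)$,
$(\wP,\lambda)$, $(\wF_H,\mathsf v)$ and $(\wF_P,\lambda\mathsf v)$. For $\omega=1$ or $\omega_y$,
\begin{equation}\label{eq:eval}
X[\omega\chi_y^2]=\sum_j(\omega\chi_y^2)(\xi_j)\sh(\ka_j)X_0(\bar\lambda(\ka_j))
+\tfrac12\la\omega\chi_yz,X_0(\Lambda)\chi_yz\ra
\end{equation}
up to an error that is $O(\delta)$ in $L^1(dy)$. Indeed, the main terms come from
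\eqref{eq:quad} and \eqref{eq:solflux}. The terms containing a product $S_iS_j$ or $S_jz$ are
$O_\delta(\delta^{A/2})$, and so are the differences between the point masses and their
values on exact solitary waves. The cubic terms in $z$ are $O(\delta)$. The point masses of
the waves of size less than $\delta$ add up to $O(\delta)$. The variation of the weight
contributes $O((\delta L)^{-1})$.

Let $\mu_y$ be the sum of the masses $\chi_y(\xi_j)^2\sh(\ka_j)$ at $\bar\lambda(\ka_j)$ and
half the spectral measure of $\Lambda$ for the vector $\chi_yz$. Let $|\mu_y|$ be its total mass
and $\lambda_y$ its mean, and put
$$\cV_y=\iint(\lambda-\lambda')^2d\mu_yd\mu_y=2|\mu_y|\int(\lambda-\lambda_y)^2d\mu_y,
\qquad\cV=\int\cV_ydy.$$
The function $|\mu_y|$ is bounded in $L^1\cap L^\infty(dy)$. By \eqref{eq:eval},
\begin{gather*}
I_1=\frac12\iiint(\lambda-\lambda')(\mathsf v(\lambda)-\mathsf v(\lambda'))d\mu_yd\mu_ydy
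+O(\delta)\ge C^{-1}\cV-C\delta,\\
|I_2|\le\int|\mu_y|\,\bigl|(\wP-\lambda_y\wH)[\omega_y\chi_y^2]\bigr|dy+C\delta
\lesssim\cV^{\frac12}+\delta.
\end{gather*}
Thus $\dot{\mathcal M}\ge(2CL)^{-1}\cV-O(L^{-1-2\beta}+\eps\cD)$ at these times. Since
$\eps\int\cD\le1$, it remains to prove that
\begin{equation}\label{eq:org}
\delta_\nu(t,L)^2\lesssim_\nu\cV+\delta.
\end{equation}

We may assume that $\cV+\delta$ is less than a high power of $\nu$. Given an interval $\Delta$ of
length $L$, choose $y$ such that $\cV_y\le\cV$ and $\chi_y=1$ on the $L$-neighborhood $\Delta'$ of
$\Delta$. The waves centered outside $\Delta'$ are negligible on $\Delta$.

Suppose that $\Delta'$ contains a wave $(\ka,\xi)$ with $|\ka|\ge\nu$. Then
$\int(\lambda-\bar\lambda(\ka))^2d\mu_y\lesssim_\nu\cV$. Hence $\chi_yz$ and the waves in
$\Delta'$ with $\ka_j/\ka\le\frac12$ have total energy $O_\nu(\cV)$. The other waves in $\Delta'$
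satisfy $|\ka_j-\ka|\lesssim_\nu\cV^{1/2}$, and $e^{-|\ka||\xi_i-\xi_j|}\le\delta$ by Lemma
\ref{lem:waves} (ii). So (A) holds with the accuracy required in \eqref{eq:org}.

Suppose that there is no such wave. Then $\|u\|_{l^\infty(\Delta)}\lesssim\nu^2+\delta$. By
\eqref{eq:EL} and (P1), $\|(\Lambda-\bar\lambda(\ka_j))S_j\|\lesssim\nu^2\|S_j\|$. Therefore
$$\|(\Lambda-\lambda_y)u\|_{l^2(\Delta)}^2\lesssim
\min\bigl(|\mu_y|,\cV/|\mu_y|\bigr)+\nu^4+\delta\le\cV^{\frac12}+\nu^4+\delta,$$
and (B) holds.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}
\label{sec:proof}
The main step is the following a priori estimate.
\begin{lemma}\label{lem:apriori}
Assume \eqref{eq:boot}. Then for all small $s>0$, uniformly in $T$,
$$\bigl|\{t\in[0,T]:\varrho(t)>s^3\}\bigr|+\int_0^T\sum_{|\ka_j|\ge s}d_j^2\,dt\lesssim_s1.$$
\end{lemma}
To prove it, we need to know that the states (A) and (B) persist. Lemma \ref{lem:train} will
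be proved in Section \ref{sec:train} and Lemma \ref{lem:mono} in Section \ref{sec:toda}.

\begin{lemma}\label{lem:train}
Let $0<\ka\le\ka_*/2$ and $N\ka^3\le C_0$, and let $\delta\le C^{-1}\ka^m$ with $C$ and $m$
sufficiently large. Let $u(t)$ be a solution of \eqref{eq:FPU} such that
$$\Bigl\|u(0)-\sum_{j=1}^NS_{\ka,\xi_j^0}\Bigr\|\le\delta,\qquad
e^{-\ka(\xi_j^0-\xi_{j+1}^0)}\le\delta^2.$$
Then $u(t)$ has waves $(\ka_j(t),\xi_j(t))$, $1\le j\le N$, for all $t\in\R$, and with
$l_j=\xi_j-\xi_{j+1}$,
\begin{equation}\label{eq:tr1}
|\xi_j(0)-\xi_j^0|+|\ka_j-\ka|+\Bigl\|u-\sum_jS_j\Bigr\|+e^{-\ka l_j}+d_j\lesssim_\ka\delta.
\end{equation}
Furthermore, for $t\ge0$ and $1\le j<N$, let
$$f_j=-\la JH'(S_j),H'(S_{j+1})-S_{j+1}\ra,\qquad\cI_j=\int_0^tf_j,\qquad
o_j=e^{-\frac74\ka l_j(t)},$$
and let these be $0$ for $j=0,N$. Then $-O_\ka(\delta^2)\le\cI_j\le O_\ka(\delta)$ and
\begin{gather}
\label{eq:tr2}
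\sh(\ka_j(t))-\sh(\ka_j(0))=\cI_j-\cI_{j-1}+O_\ka(\delta^2+o_j+o_{j-1}),\\
\label{eq:tr3}
\int_0^td_j^2\lesssim_\ka|\cI_j|+|\cI_{j-1}|+\delta^2+o_{j-1}.
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:mono}
Let $u(t)$ be a solution of the Toda lattice with finitely supported data such that
$\|u(0)\|+|\lambda_0|\lesssim1$ and
$\|u(0)\|_{l^\infty}+\|(\Lambda-\lambda_0)u(0)\|\lesssim\nu$. Then
$\sup_t\|u(t)\|_{l^\infty}\lesssim\nu^{1/48}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
Let $\nu=s^{200}$ and $\sigma=\nu^{m_1}$, and let $\ell_0\simeq\nu^{-m_2}$ be a power of $2$.
Here $m_1$ and then $m_2$ are large absolute constants.

\smallskip\noindent\emph{Step 1: the choice of the scale.}
Let $\ell\ge\ell_0$ be a power of $2$ and $[t-\ell,t+\ell]\subset[0,T]$. We call $(t,\ell)$ an
\emph{event} if
$$\frac1\ell\int_{t-\ell}^{t+\ell}\delta_\nu(t',\ell)^2dt'\ge\sigma.$$
We select pairs as follows. Start with $(0,\ell_0)$ and $(T,\ell_0)$. For
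$\ell=\ell_0,2\ell_0,\dots$, add events $(t,\ell)$ one by one, as long as there is one whose
time is at distance at least $\ell^{1+\beta}$ from all the times already selected.
Denote the selected pairs by $(\tau_i,L_i)$, $1\le i\le n$, and put
$$L(t)=2\min_i\bigl(L_i^{1+\beta}+|t-\tau_i|\bigr)^{1/(1+\beta)}.$$
Then $|\dot L|\le2L^{-\beta}$ up to a factor that is harmless in Lemma \ref{lem:virial}, and
$\int L^{-1-2\beta}dt\lesssim n\ell_0^{-\beta}$. The intervals $|t-\tau_i|\le L_i$ of the
selected events are disjoint, and $L_i\le L\le4L_i$ on them. Lemma \ref{lem:virial} gives
$$\frac{(n-2)\sigma}4\le\int_0^T\delta_\nu(t,L)^2\frac{dt}L\lesssim_\nu1+n\ell_0^{-\beta}.$$
If $m_2$ is large, the last term is absorbed, and we obtain
\begin{equation}\label{eq:count}
n+\int_0^T\bigl(\delta_\nu(t,L)^2+L^{-2\beta}\bigr)\frac{dt}L\lesssim_s1.
\end{equation}
We call $t$ \emph{regular} if $L(t)>100\ell_0$. The other times form at most $n$ intervals of
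total length $O_s(1)$. By the maximality of the selection, every event $(t,\ell)$ satisfies
$L(t)\le4\ell$. Hence for any fixed $c_1>0$, if $\ell$ is a power of $2$ with
$\ell_0\le\ell<L(t)/4$, then
\begin{equation}\label{eq:light}
\delta_\nu(t_0,\ell)^2\lesssim\sigma\quad\text{for some $t_0$ with $|t_0-t|\le c_1\ell/2$.}
\end{equation}

\smallskip\noindent\emph{Step 2: persistence.}
Fix a small $c_1=c_1(E)$. By Gronwall's inequality with an exponential weight, two solutions
that agree at time $t_0$ on an interval of length $\ell$ differ by $O(e^{-\ell/20})$ on its
middle three quarters for $|t-t_0|\le4c_1\ell$.

Suppose that $u(t_0)$ satisfies (A) on an interval $\Delta$ of length $\ell\ge\ell_0$, with
$\delta^2\lesssim\sigma$. We apply Lemma \ref{lem:train}, after a reflection if $\ka<0$, to the
solution that equals $u(t_0)$ on $\Delta$ and $\sum S_{\ka,\xi_j}$ outside $\Delta$ at time
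$t_0$. By Lemma \ref{lem:waves}, its waves in the middle half of $\Delta$ agree with waves of
$u(t)$ up to errors $O(e^{-\nu\ell/C})$, for $|t-t_0|\le4c_1\ell$. These errors are
$O(\ell^{-1})$ even after integration in time. By \eqref{eq:tr1} and Lemma \ref{lem:waves} (ii),
every wave of $u(t)$ of size at least $s/8$ in the middle third of $\Delta$ is obtained in
this way. We refer to these waves as a \emph{train}.

Let $t$ be regular and $|u(t,x)|\ge s^3$. Take $t_0$ from \eqref{eq:light} with $\ell=\ell_0$, and
let $\Delta$ be the interval of length $\ell_0$ centered at $x$. We claim that (B) fails on
$\Delta$ at time $t_0$. Otherwise, multiply $u(t_0)$ by a cut-off supported in $\Delta$ that equals
$1$ on its middle half and has slope $O(\ell_0^{-1})$. By Lemma \ref{lem:mono}, the Toda evolution
of this state is $O(s^4)$. By Lemma \ref{lem:lip}, its evolution under \eqref{eq:FPU} differs from the
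Toda evolution by $O(\ell_0^4s^{3(p-1)})=O(s^4)$ for $|t'-t_0|\le\ell_0$, as long as it stays below $s^3$.
Hence it remains $O(s^4)$, which contradicts $|u(t,x)|\ge s^3$. So (A) holds, and by \eqref{eq:tr1}
a wave of the train covers $x$. We have proved that $\varrho(t)\le s^3$ at regular times, which is
the first half of the lemma.

Next let $t$ be regular and let $j$ be a wave of $u(t)$ of size at least $s/4$. We claim that
for every power $\ell$ of $2$ with $\ell_0\le\ell<L(t)/4$,
\begin{equation}\label{eq:persist}
\text{the wave exists and $|\ka_j(t')-\ka_j(t)|\le s^2$ for $|t'-t|\le c_1\ell$.}
\end{equation}
For $\ell=\ell_0$, this follows from the preceding paragraph and \eqref{eq:tr1}. If it is true for
$\ell/2$, the wave is present at the time $t_0$ given by \eqref{eq:light}. So (B) fails on the
interval of length $\ell$ centered at it, the wave belongs to a train, and \eqref{eq:tr1} gives
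\eqref{eq:persist} for $\ell$.

\smallskip\noindent\emph{Step 3: summation of the impulses.}
By symmetry, it suffices to treat $\ka_j>0$. Divide a component of the set of regular times into
consecutive cells, each of length $c_1L/100$ with $L$ evaluated at its left end. In the $k$-th cell,
choose a power $\ell_k$ of $2$ in $(L/16,L/8]$ and a time $t_k$ at which $\delta_\nu(\cdot,\ell_k)^2$
does not exceed its mean over the cell. Put $\delta_k=\delta_\nu(t_k,\ell_k)+\ell_k^{-\beta}$.
Since $(t_k,\ell_k)$ is not an event, and by \eqref{eq:count},
\begin{equation}\label{eq:dk}
\delta_k^2\lesssim\sigma,\qquad\sum_k\delta_k^2\lesssim_s1.
\end{equation}
The intervals $[t_k,t_{k+1}]$ cover the component except for a set of measure $O(\ell_0)$. By
\eqref{eq:persist}, a wave whose size is at least $s/4$ at some time in $[t_k,t_{k+1}]$ exists on the whole
interval. It belongs to a train centered at it, to which Lemma \ref{lem:train} applies from time $t_k$
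with $\delta=\delta_k$.

Call two consecutive waves of a train \emph{neighbors} if their distance at time $t_k$ is at most
$s^4L(t_k)$. Their impulse $\cI_j$ over $[t_k,t_{k+1}]$ depends only on these two waves. They also satisfy
$o_j\lesssim\delta_{k+1}^2$, because (A) holds around them at time $t_{k+1}$. Relative speeds in a train
are $O_s(\delta_k)\ll s^4$. Therefore consecutive waves that are not neighbors stay at distance at least $s^4L/2$,
and their $\cI_j$ and $o_j$ are negligible.

Let $\Psi$ be smooth and nondecreasing, with $\Psi=0$ below $\sh(s/2)$, $\Psi'=1$ above $\sh(3s/4)$ and
$\Psi''=O_s(1)$. Put $\Psi_i=\Psi(\sh(\ka_i))$ and $\Psi_i'=\Psi'(\sh(\ka_i))$. At time $t_k$, define
$$Z_k=\sum_{\xi_i>\xi_{i'}}\chi_{ii'}(\Psi_i-\Psi_{i'})=\sum_i\omega_i\Psi_i,\qquad
\chi_{ii'}=\chi\Bigl(\frac{10^3(\xi_i-\xi_{i'})}{L(t_k)}\Bigr),$$
where the sums run over the waves with $\ka\ge s/4$ and
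$\omega_i=\sum_{i'}\sgn(\xi_i-\xi_{i'})\chi_{ii'}$. Clearly $Z_k=O_s(1)$. A pair that contributes
to $Z_k$ or $Z_{k+1}$ lies in one train. For such a pair, both $\Psi_i-\Psi_{i'}$ and the
increment of $\chi_{ii'}$ are $O_s(\delta_k)$. Hence \eqref{eq:tr1}, \eqref{eq:tr2} and a summation by parts give
$$Z_{k+1}-Z_k=\sum_{\text{neighbors}}\cI_j(\omega_j\Psi_j'-\omega_{j+1}\Psi_{j+1}')
+O_s(\delta_k^2+\delta_{k+1}^2).$$
We have $\cI_j(\Psi_j'-\Psi_{j+1}')=O_s(\delta_k^2)$. Since there are $O(s^{-3})$ waves in the sum,
neighbors satisfy $\omega_j-\omega_{j+1}=2+O(s)$. Using $\cI_j\ge-O_s(\delta_k^2)$, we obtain
$$\sum_{\text{neighbors}}\Psi_j'|\cI_j|\le Z_{k+1}-Z_k+O_s(\delta_k^2+\delta_{k+1}^2).$$
We sum over $k$ and use \eqref{eq:tr3} and \eqref{eq:dk}. This bounds the integral of
$\sum_{\ka_j\ge s}d_j^2$ over the component by $O_s(1)$. There are $O_s(1)$ components, and the
remaining times have measure $O_s(1)$.
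\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Choose $K$ larger than the exponent in Lemma \ref{lem:apriori} and sum over dyadic $s$. We find
that \eqref{eq:boot} implies $\int_0^T\cD\le C$, with $C$ independent of $T$ and $\eps$. If
$\eps^{-1/10}>C$, it follows by continuity that
\begin{equation}\label{eq:global}
\int_0^\infty\cD(t)dt\le C.
\end{equation}
The last assertion of the theorem follows by applying Lemmas \ref{lem:waves} (ii) and \ref{lem:rem} to the
waves of size at least $\delta$, at the times when $\cD\le\delta^{3K}$.

Let $s>0$ and let $T_s$ be large. Consider a wave with $|\ka_j|\ge s$ and $\vartheta_j=1$ at some time
$t\ge T_s$. As long as $|\ka_j|\ge s/2$ and $t\ge T_s$, the integral of $d_j^2$ is small by \eqref{eq:global}. Then
$d_j$ is small because $d_j^2$ is Lipschitz, and the total variation of $\ka_j$ is small by \eqref{eq:mod}.
Hence the wave exists on $[T_s,\infty)$, $d_j(t)\to0$, and $\ka_j(t)$ has a nonzero limit. We list all the curves
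obtained as $s\to0$ in the order of their limiting sizes, and we put $x_j=\xi_j$ for large $t$. Lemma
\ref{lem:waves} gives \eqref{eq:param} and the summability of the cubes of the limits.

Suppose that $s$ is not one of the limiting sizes and that $k$ of them exceed $s$. Let
$z=u-\sum_{j\le k}S_j(t)=v_k+o(1)$. By Lemma \ref{lem:rem},
$\|z(t)\|_{l^\infty}\lesssim s^2+\varrho(t)+o(1)$. Since $\varrho\in L^K(0,\infty)$ and $\dot z$ is bounded,
$\limsup_{t\to\infty}\|z(t)\|_{l^\infty}\lesssim s^2$. Together with \eqref{eq:param}, this proves \eqref{eq:res}.

Finally, let $1<c'<c$ and $\psi=1+\tanh a(x-c't-x_0)$. The difference $\dot z-JH'(z)$ consists of the
modulation terms and of terms bounded by $|z|\sum|S_j|+\sum_{i\ne j}|S_iS_j|$. By Lemma \ref{lem:waves}, its
pairing with $|z|$ is $O_s(\sum_{j\le k}d_j^2)$. If $a$ and $s$ are small, \eqref{eq:kato} gives
$\frac{d}{dt}\sum\psi h_x(z)\le O_s(\sum_{j\le k}d_j^2)$ for large $t$. We integrate from a large time and then
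take $x_0$ large. This proves $\|z(t)\|_{l^2(x\ge ct)}\to0$, and \eqref{eq:cone} follows by reflection.
\end{proof}

\section{Stability of trains of equal solitary waves}
\label{sec:train}
In this section we prove Lemma \ref{lem:train}. By the symmetry $(t,x)\mapsto(-t,-x)$, we may assume $t\ge0$.
Note that $N=O_\ka(1)$. Let $z=u-\sum_jS_j$, $y_j=x-\xi_j$ and
\begin{gather*}
F_j=e^{-2\ka_jl_j},\qquad F_j'=e^{-2\ka_{j+1}l_j},\qquad F=\sum_j(F_j+F_j'),\\
D^2=\sum_j\|e^{-\ka|y_j|/2}z\|^2,\qquad M=D+F^{\frac45},\qquad\Theta=\int_0^tM^2,\\
X=\sup_{[0,t]}\Bigl(\max_j|\ka_j-\ka|+\|z\|+F^{\frac12}\Bigr),\qquad\eta=X+\eps\ka^p.
\end{gather*}
By Lemma \ref{lem:waves}, the waves exist at $t=0$ and $X\lesssim_\ka\delta$ there. We assume
$X\le\delta^{1/2}$ and prove that $X^2+\Theta\lesssim_\ka\delta^2$. The decay of the profiles and
\eqref{eq:mod} give
\begin{gather}
\label{eq:basic1}
d_j^2\lesssim_\ka D^2+F_j+F_{j-1}',\qquad|\dot\ka_j|+|\dot\xi_j-c(\ka_j)|\lesssim_\ka M,\\
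\label{eq:basic2}
|S_iS_j|\lesssim F^{\frac45}e^{-\frac35\ka\min(|y_i|,|y_j|)}\quad(i\ne j).
\end{gather}
Moreover, $\sum_x|S_iS_jS_k|\lesssim_\ka F^{8/5}$ if two of the three indices differ by at least $2$.

First we compute the force between neighbors. Let $U_j=\sum_{i\le j}S_i$, $U_j'=\sum_{i>j}S_i$,
$Y_j=Y(U_j)$ and $Y_j'=Y(U_j')$. We use \eqref{eq:Y} with $u-U_j=z+U_j'$. By \eqref{eq:basic1} and
\eqref{eq:basic2}, its second term and all the terms containing $z$ are $O_\ka(M^2)$. What remains equals
$-\la JH'(U_j),H'(U_j')-U_j'\ra+O(\|U_jU_j'\|^2)$. Here we may replace $U_j$ and $U_j'$ by $S_j$ and
$S_{j+1}$, with an error $O_\ka(F^{8/5})$. Thus
\begin{equation}\label{eq:Yj}
\dot Y_j=f_j+O_\ka(M^2),\qquad\dot Y_j'=-f_j'+O_\ka(M^2),
\end{equation}
where $f_j'=\la JH'(S_{j+1}),H'(S_j)-S_j\ra$. On $\Z+\frac12$, we have
$-\pd_\xi S^0_{\ka,\xi}=8\ka\sinh^2\ka\,e^{2\ka y}+O(e^{7\ka y/2})$ for all $y=x-\xi$. Since
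$JH'(S)=c\,\pd_\xi S$ and $V_0'(r)-r=V_0(r)>0$, (P1) gives
\begin{equation}\label{eq:f}
\begin{gathered}
f_j=(\omega(\xi_{j+1})+O_\ka(\eta))F_j+O_\ka(F^{\frac85}),\\
\omega(\xi)=8\sinh^3\ka\sum_{x\in\Z+\frac12}e^{2\ka(x-\xi)}V_0(S^0_{\ka,\xi}(x)).
\end{gathered}
\end{equation}
The function $\omega$ is positive and $1$-periodic, and $\omega^{\pm1}=O_\ka(1)$. The same formula holds for
$f_j'$, with $\omega(-\xi_j)$ and $F_j'$. Since $|Y(U+U')-Y(U)-Y(U')|\lesssim\la|U|,|U'|\ra$, we also have
\begin{equation}\label{eq:add}
Y_j-Y_{j-1}=\sh(\ka_j)+O_\ka(o_{j-1}),\qquad Y_j+Y_j'-Y_N=O_\ka(o_j),\qquad o_j\le F^{\frac45}.
\end{equation}
In particular, $Y_j$ and $Y_j'$ vary by $O_\ka(X)$. Integrating \eqref{eq:Yj}, we obtain
\begin{equation}\label{eq:intF}
\int_0^tF\lesssim_\ka X+\Theta,\qquad\int_0^tF^{\frac85}\lesssim_\ka X^{\frac15}(X^2+\Theta).
\end{equation}

\begin{claim}\label{cl:1}
We have $X^2\lesssim_\ka\delta^2+\Theta$.
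\end{claim}
\begin{proof}
By the convexity of $H$, $\|z\|^2\simeq H(u)-Y_N$. Since $f_N=0$, \eqref{eq:Yj} gives the bound for $\|z\|$.

Let $\mu_j=Y_j-Y_{j-1}-\sh(\ka)$ and $\gamma=c'(\ka)/\sh'(\ka)>0$. By \eqref{eq:basic1},
\eqref{eq:Yj} and \eqref{eq:add},
$$\dot\mu_j=f_j-f_{j-1}+O_\ka(M^2),\qquad
\dot F_j=-2\ka\gamma(\mu_j-\mu_{j+1})F_j+O_\ka(M^2+X^2F).$$
Let $\bar\omega$ be the mean of $\omega$, let $\Omega$ be the primitive of $\omega-\bar\omega$ with
$\Omega(0)=0$, and put
$$\mathcal E=\frac12\sum_j\mu_j^2+\frac{\bar\omega}{2\ka\gamma}\sum_jF_j
-\frac1{c(\ka)}\sum_j\Omega(\xi_{j+1})(\mu_j-\mu_{j+1})F_j.$$
By \eqref{eq:f}, the terms of the form $(\mu_j-\mu_{j+1})F_j$ cancel in $\dot{\mathcal E}$, and
$|\dot{\mathcal E}|\lesssim_\ka M^2+\eta XF$. The last sum in $\mathcal E$ is $O_\ka(X\sum F_j)$. So
\eqref{eq:intF} gives
$$\sum_j(\mu_j^2+F_j)\lesssim_\ka\delta^2+\Theta+\eta X^2.$$
Finally, $|\ka_j-\ka|\lesssim_\ka|\mu_j|+F^{4/5}$ and $|F_j'-F_j|\lesssim_\ka XF^{4/5}$. The terms of
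higher order in $X$ and the term $\eta X^2$ are absorbed.
\end{proof}

Next we estimate $D$. If radiation could be amplified by a constant factor at each wave, the
result would be exponentially large in $N$. We exclude this by using a conserved quadratic form of
the linearized Toda equation. Let
$$\cA_\xi=JH_0''(S^0_{\ka,\xi}),\qquad
\cN_\xi=\spann\{\pd_\xi S^0_{\ka,\xi},\pd_\ka S^0_{\ka,\xi}\}.$$
Let $\lambda_{\max}(u)$ be the top eigenvalue of the Jacobi operator of Section \ref{sec:toda}. Near
$S^0_{\ka,\xi}$, the functional
$$H_0(u)-\int_2^{\lambda_{\max}(u)}\sqrt{\lambda^2-4}\,d\lambda$$
is smooth and is conserved by the Toda flow. It is nonnegative by \eqref{eq:trace}, and it vanishes on
the solitons. Write its quadratic part at $S^0_{\ka,\xi}$ as $\frac12\|z\|^2+\cK_\xi(z,z)$. This form
is nonnegative, has $\cN_\xi$ in its kernel, and is conserved by the linearized flow. That is,
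\begin{equation}\label{eq:K1}
\la z,\cA_\xi z-n\ra+2\cK_\xi(z,\cA_\xi z-n)+c(\ka)\pd_\xi\cK_\xi(z,z)=0\quad\text{for $n\in\cN_\xi$.}
\end{equation}
The vanishing of the first variation shows that the square of the top eigenfunction is proportional to
$b_n$. The spectral gap is $\lambda(\ka)-2\ge\ka^2$. Thus the second order perturbation formula for a simple
eigenvalue gives
\begin{equation}\label{eq:K2}
|\cK_\xi(z,z')|\lesssim_\ka\|e^{-\ka|\cdot-\xi|}z\|\,\|e^{-\ka|\cdot-\xi|}z'\|.
\end{equation}
By \eqref{eq:K1}, $\pd_\xi\cK_\xi$ obeys the same bound. We also need the following linear estimate,
which is proved in Appendix \ref{sec:linear}.
\begin{lemma}\label{lem:linear}
Let $\xi=\xi_0+c(\ka)t$ and $\|w\|_*=\|e^{\ka(x-\xi)/16}w\|$, and let $[w]$ be the distance from $w$ to
$\cN_\xi$ in this norm. If $\dot w=\cA_\xi w$, then $[w(t)]\lesssim_\ka e^{-\ka^3t/C}[w(0)]$ for $t\ge0$.
\end{lemma}

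\begin{claim}\label{cl:2}
Let $R\ge1$ and $\rho=e^{-\ka R/8}$. If $\eta\le\rho^2$ and $\min_jl_j\ge8R$ on $[0,t]$, then
$$\int_0^tD^2\lesssim_\ka\rho^{-3}\Bigl(\delta^2+\int_0^tF^{\frac85}\Bigr)+\rho(X^2+\Theta).$$
\end{claim}
\begin{proof}
By (P1), \eqref{eq:basic1} and \eqref{eq:basic2},
\begin{equation}\label{eq:z}
\dot z=JH'(z)+\sum_j\{(\cA_{\xi_j}-J)z-n_j\}+e,\qquad
\|e^{\ka\min_j|y_j|/2}e\|\lesssim_\ka\eta M+F^{\frac45},
\end{equation}
where $n_j\in\cN_{\xi_j}$ has coefficients $O_\ka(M)$. Fix $k$ and put
$$\psi=1+\tanh\tfrac\ka4(y_k-R),\qquad
\mathcal Q=\sum_x\psi h_x(z)+\sum_j\psi(\xi_j)\cK_{\xi_j}(z,z).$$
Every $\xi_j$ is at distance at least $R$ from $\xi_k+R$, and so
$|\psi(x)-\psi(\xi_j)|+\psi'(\xi_j)\lesssim\rho^4e^{\ka|y_j|/2}$. We differentiate $\mathcal Q$ and apply
\eqref{eq:kato} to the term $JH'(z)$, noting that $c(\ka)-c(\ka/4)\gtrsim\ka^2$. In the $j$-th term of
the sum, we replace $\psi$ by $\psi(\xi_j)$, $H'(z)$ by $z$ and $\dot\xi_j$ by $c(\ka)$, and inside
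$\cK_{\xi_j}$ we replace $\dot z$ by $\cA_{\xi_j}z-n_j$. The result is $\psi(\xi_j)$ times the left side of
\eqref{eq:K1}, which is zero. Estimating the errors by \eqref{eq:K2} and \eqref{eq:z}, we obtain
$$\dot{\mathcal Q}+C^{-1}\ka^2\sum_x\psi'z^2\le O_\ka(\rho^2M^2+DF^{\frac45}).$$
For $j\ge k$ we have $\psi(\xi_j)\lesssim\rho^4$. For $j<k$ we apply the nonnegativity of
$\frac12\|z\|^2+\cK_{\xi_j}(z,z)$ to the restriction of $z$ to $|y_j|\le R$. It follows that
$\mathcal Q\ge-O_\ka(\rho^2X^2)$. Hence
\begin{equation}\label{eq:flux}
\int_0^t\sum_x\psi'z^2\lesssim_\ka\delta^2+\rho^2(X^2+\Theta)+\rho^{-2}\int_0^tF^{\frac85}.
\end{equation}

Let $z_k=\chi_0(y_k-R)z$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$.
We use the norm $\|\cdot\|_*$ centered at $\xi_k$. Its weight is $O(\rho^{-1/2})$ on the support of $z_k$ and
$O(\rho^4)$ at the waves behind $\xi_k$. By \eqref{eq:z},
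\begin{gather*}
\dot z_k=\frac{\dot\xi_k}{c(\ka)}\cA_{\xi_k}z_k-n_k+f,\\
\|f\|_*\lesssim_\ka\eta\|z_k\|_*+\rho^{-\frac12}\bigl(\|(\psi')^{\frac12}z\|+\rho^2M+F^{\frac45}\bigr).
\end{gather*}
By \eqref{eq:orth}, the pairings of $z_k$ with $H_0'(S^0_{\ka,\xi_k})$ and $\pd_\xi S^0_{\ka,\xi_k}$ are
$O_\ka(\rho^2M+F^{4/5})$. Thus $\|z_k\|_*\lesssim_\ka[z_k]+\rho^2M+F^{4/5}$. We take $\xi_k/c(\ka)$ as a new
time variable and use Lemma \ref{lem:linear}, Duhamel's formula and Young's inequality. The term $n_k$ does
not contribute to $[z_k]$, and the term $\eta\|z_k\|_*$ is absorbed. We get
$$\int_0^t\|z_k\|_*^2\lesssim_\ka\rho^{-1}\Bigl(\delta^2+\int_0^t\sum_x\psi'z^2+\rho^4\Theta
+\int_0^tF^{\frac85}\Bigr).$$
Since $\|e^{-\ka|y_k|/2}z\|^2\lesssim_\ka\|z_k\|_*^2+\sum\psi'z^2$, the claim follows from \eqref{eq:flux}
by summing over $k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:train}]
Choose $\rho=C^{-1}\ka^m$ so small that the last term in Claim \ref{cl:2} can be absorbed with the help of
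Claim \ref{cl:1}. The assumptions of Claim \ref{cl:2} hold if $p$ is large and $\eps$ and $\delta$ are as
small as stated. By \eqref{eq:intF}, we obtain
$X^2+\Theta\lesssim_\ka\delta^2+X^{1/5}(X^2+\Theta)$, and hence $X^2+\Theta\lesssim_\ka\delta^2$.
This improves the assumption $X\le\delta^{1/2}$, so it holds for all $t$, and \eqref{eq:tr1} follows.

The bounds on $\cI_j$ follow from \eqref{eq:f} and \eqref{eq:intF}, and \eqref{eq:tr2} follows from
\eqref{eq:Yj} and \eqref{eq:add}. The same formulas show that $\int_0^tf_j'=\cI_j+O_\ka(\delta^2+o_j)$.
Therefore $\int_0^tF_j\lesssim_\ka|\cI_j|+\delta^2$ and $\int_0^tF_j'\lesssim_\ka|\cI_j|+\delta^2+o_j$.
With \eqref{eq:basic1}, this proves \eqref{eq:tr3}.
\end{proof}

\section{Dispersive property of the Toda lattice}
\label{sec:toda}
Throughout this section $V=V_0$. Let $a_n=e^{r_n/2}$ and
$$(\cL g)_n=a_ng_{n+1}+a_{n-1}g_{n-1}+b_ng_n,\qquad
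(\mathcal Bg)_n=\tfrac12(a_{n-1}g_{n-1}-a_ng_{n+1}).$$
The Toda lattice is equivalent to $\dot\cL=[\mathcal B,\cL]$. We begin with Lemma \ref{lem:lip}, which
rests on the total positivity of Karlin and McGregor \cite{KM}.

\begin{proof}[Proof of Lemma \ref{lem:lip}]
By the nonlinear variation of constants formula, it suffices to show that the flow has Lipschitz constant
$O((1+|t|)^3)$ on bounded sets of $l^\infty$. We may assume $t\ge0$. It is enough to prove the bound for
finite chains with free ends, uniformly in their length, because their solutions converge locally to those of
the infinite chain.

For a chain with sites $1,2,\dots$, let $\tau_n(t)$ be the $n$-th leading principal minor of $e^{-t\cL(0)}$.
The solution is given by (\cite{Sy})
$$\pd_t\log\tau_n=-\sum_{k\le n}b_k,\qquad\pd_t^2\log\tau_n=a_n^2,\qquad
r_n(t)=r_n(0)+\log\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}.$$
After conjugation by $(-1)^k$, the matrix $-\cL(0)$ has off-diagonal entries $e^{r_k/2}>0$. The generator
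that it induces on the $n$-th exterior power has off-diagonal entries $e^{r_k/2}$ or $0$, and its diagonal is
linear in $b$. Its Dyson series expresses $\tau_n(t)$ as a positive superposition of exponentials of linear
functions of $u(0)$. Hence
$$\log\tau_n(t)+t\sum_{k\le n}b_k(0)$$
is a convex function of $u(0)$. It lies between $0$ and $\|\cL(0)\|^2t^2$. A convex function that is $O(t^2)$
on a ball has Lipschitz constant $O(t^2)$ on the ball of half the radius. So $r_n(t)$ has Lipschitz constant
$O(1+t^2)$. Integrating $\dot b_n=a_{n-1}^2-a_n^2$ gives the bound for $b_n(t)$.
\end{proof}

Next we recall some scattering theory (\cite[Chapters 10--13]{Te}). Suppose that $u$ decays faster than
exponentially; this is preserved by the flow. Let $\lambda=\zeta+\zeta^{-1}$ with $0<|\zeta|\le1$, and write
$\zeta=e^{-i\theta-y}$. The Jost solutions of $\cL f=\lambda f$ satisfy $f_\pm(n)\sim\zeta^{\pm n}$ as $n\to\pm\infty$, and
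\begin{equation}\label{eq:green}
(\lambda-\cL)^{-1}(n',n)=\frac{\sT f_+(n')f_-(n)}{\zeta^{-1}-\zeta}\quad(n'\ge n),\qquad
\frac1\sT=\frac{\det\bigl((\lambda-\cL)(\lambda-\cL_0)^{-1}\bigr)}{\prod_na_n},
\end{equation}
where $\cL_0$ corresponds to $u=0$. For $y=0$ we have $\sT f_-=\bar f_++\sR f_+$ and $|\sT|^2+|\sR|^2=1$.
The flow preserves $\sT$ and $|\sR|$, and $F_\pm=e^{\pm t(\zeta^{-1}-\zeta)/2}f_\pm$ solve
$\dot F=\mathcal BF$. The Wronskian of two solutions of $\cL g=\lambda g$ and $\dot g=\mathcal Bg$ is independent
of $(t,n)$. The determinant formula gives
\begin{equation}\label{eq:logT}
\bigl|\log|\sT|\bigr|\lesssim\frac{\|u\|_{l^1}}{\dist(\lambda,\operatorname{spec}\cL)},\qquad
|\log\sT|\lesssim\frac{\|u\|_{l^1}}{|\Im\lambda|}
\end{equation}
for bounded $\lambda$.

Let $\mu$ be the sum of the measure $\frac2\pi\sin^2\theta\log|\sT|^{-2}d\theta$ on $\lambda=2\cos\theta$ and, for
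each eigenvalue, the measure $\sqrt{\lambda^2-4}\,d\lambda$ on the segment joining that eigenvalue to $[-2,2]$.
We use the following sum rules of Case type (see \cite{KS,Te}):
\begin{equation}\label{eq:trace}
\begin{gathered}
\int d\mu=H_0(u),\qquad\int\lambda\,d\mu=P(u),\\
\int\lambda^2d\mu=\tfrac14\tr(\cL^4-\cL_0^4)-\tr(\cL^2-\cL_0^2)-\sum_nr_n.
\end{gathered}
\end{equation}
Indeed, if $-\log\sT=\sum c_k\zeta^k$, the left sides are $2c_0-c_2$, $c_1-c_3$ and $2c_0-c_4$ by the
Poisson--Jensen formula, and the right sides follow from \eqref{eq:green}. Expanding the right sides, we obtain
\begin{equation}\label{eq:var}
\int(\lambda-\lambda_0)^2d\mu=\tfrac12\|(\Lambda-\lambda_0)u\|^2+O(\|u\|_{l^\infty}\|u\|^2).
\end{equation}
By \eqref{eq:trace}, there are $O(\gamma^{-3})$ eigenvalues $\lambda(\ka)$ with $|\ka|\ge\gamma$.

The next lemma identifies the states that have little reflection and only one cluster of eigenvalues.
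\begin{lemma}\label{lem:struct}
Let $u$ decay faster than exponentially and let $\|u\|\lesssim1$. Suppose that
$\int_0^\pi|\sR|d\theta\le\sigma$ and that the spectrum of $\cL$ lies within $\sigma$ of
$[-2,2]\cup\{\lambda_1\}$, where $2\le|\lambda_1|\lesssim1$. Then
$\|u\|_{l^\infty}\lesssim|\lambda_1|-2+\sigma^{1/6}$. If $\lambda_1=\lambda(\ka)$ and
$\sigma^{1/6}\ll\ka^2$, then for every $n\in\Z$ there exists a $\xi$ such that
$$|u(x)-S^0_{\ka,\xi}(x)|\lesssim\ka^{-2}\sigma^{\frac1{24}}e^{m|\ka||x-n|}\quad\text{for all $x$.}$$
\end{lemma}
\begin{proof}
We may assume $\lambda_1\ge2$. The function $g(\lambda)=(\lambda-\cL)^{-1}(n,n)$ is decreasing in the gap
$(2+\sigma,\lambda_1-\sigma)$. So we can choose $\lambda_*\in[2,\lambda_1]$ such that
$$g_*(\lambda)=\frac{\lambda-\lambda_*}{(\lambda-\lambda_1)\sqrt{\lambda^2-4}}$$
has the same sign as $g$ on $\R\setminus[-2,2]$, except on a set of measure $O(\sigma)$. On $(-2,2)$ we have
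$g\sqrt{\lambda^2-4}=|f_+|^2(1+\sR f_+/\bar f_+)$, whose argument is $O(|\sR|)$. Hence $\log(g/g_*)$ is the
Cauchy transform of a function with bounded support and $L^1$-norm $O(\sigma)$. We compare the expansion
$g=\lambda^{-1}+b_n\lambda^{-2}+(b_n^2+a_n^2+a_{n-1}^2)\lambda^{-3}+\cdots$ with that of $g_*$ and find
$$b_n=\lambda_1-\lambda_*+O(\sigma),\qquad e_n:=w_n+w_{n-1}-b_n(\lambda_1-b_n)=O(\sigma).$$
The hypotheses are invariant under the Toda flow and $\ddot e_n$ is bounded, so $\dot e_n=O(\sigma^{1/2})$.
A direct computation gives
$$\dot e_n=e'_{n-1}-e'_n,\qquad e'_n:=(1+w_n)(b_n+b_{n+1})-\lambda_1w_n.$$
Among any $k$ consecutive integers there is one near which $|u|\lesssim k^{-1/2}$. Taking $k\simeq\sigma^{-1/3}$, we get
$e_n'=O(\sigma^{1/6})$. Thus $w_n\ge-C\sigma^{1/6}$, and the bound on $\|u\|_{l^\infty}$ follows from that on $e_n$.

The quantity $e''_n=w_nw_{n-1}-b_n^2$ satisfies $e''_{n+1}-e''_n=(b_n-b_{n+1})e_n'+O(\sigma)$. In the same way as above,
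$e_n''=O(\sigma^{1/12})$. For a soliton, $e$, $e'$ and $e''$ vanish, and $S^0_{\ka,\xi}(n)$ takes all values in
$(0,\lambda_1-2]$. Choose $|n-\xi|$ so that $S^0_{\ka,\xi}(n)=b_n+O(\sigma)$. Then the sum and the product of $w_n$
and $w_{n-1}$ agree with those for the soliton up to $O(\sigma^{1/12})$. For one choice of the sign of $n-\xi$, the values
themselves agree up to $O(\sigma^{1/24})$. Subtracting \eqref{eq:EL}, we see that the difference
$v=H_0'(u)-H_0'(S^0_{\ka,\xi})$ satisfies
$$v(x+\tfrac12)+v(x-\tfrac12)=q(x)v(x)+O(\sigma^{\frac16}).$$
Here $|q|\le\lambda_1+1$, and $|q-2|$ is at most an absolute multiple of $\ka^2$ if $\ka\le1$. The lemma follows from this
recurrence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
The spectrum lies within $O(\nu)$ of $[-2,2]$. By \eqref{eq:var},
$\int(2\cos\theta-\lambda_0)^2\sin^2\theta\,|\sR|^2d\theta\lesssim\nu$. The weight is $\gtrsim\nu^{3/4}$ outside a set of
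measure $O(\nu^{1/8})$. Hence $\int|\sR|\lesssim\nu^{1/8}$, and we apply Lemma \ref{lem:struct} with $\lambda_1=2$ at each time.
\end{proof}

We turn to Theorem \ref{thm:toda}. Let $T$ be large, and suppose for the moment that $u(0)$ is supported in an interval of length
$O(T)$. Then $\|u(t)\|_{l^1}\lesssim T^{1/2}$ on $[0,T]$. Put $\gamma=T^{-1/10000}$. We call an integer $n$
\emph{quiet} at time $t$ if
$$\sum_xe^{-\gamma^2|x-n|}u(t,x)^2\le\gamma^{100}.$$
All but $O(\gamma^{-102})$ integers are quiet. A \emph{piece} of $u(t)$ is a state $u(t)1_{(n_-,n_+]}$, where $n_\pm$ are
quiet and $0<n_+-n_-\le\gamma^{-200}$. We will show that at most times every piece satisfies the hypotheses of Lemma
\ref{lem:struct}.

Take functions $\phi_k(\theta)\ge0$ of the form $\phi(\theta/\gamma-k)$, where $\phi$ is of Gevrey class $\frac54$ and is
supported in $[-1,1]$, such that $\supp\phi_k\subset[\gamma,\pi-\gamma]$ and $\sum_k\phi_k=1$ on $[3\gamma,\pi-3\gamma]$. Such a
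$\phi$ has an extension to an arbitrarily thin complex strip over its support with
$|\bar\pd\phi|\lesssim\exp(-|\Im\cdot|^{-4}/C)$ (Dyn'kin \cite{Dy}). By Stokes' formula, for any fixed $c_2>0$,
\begin{equation}\label{eq:dbar}
\Bigl|\int\phi_kh\,d\theta\Bigr|\lesssim\frac1\gamma\int_{\supp\phi_k}\int_0^{c_2\gamma}
e^{-(\gamma/y)^4/C}|h|\,dyd\theta
\end{equation}
if $h$ is holomorphic in $\zeta$ for $y>0$ and continuous up to $y=0$. We measure the radiation of a state in the $k$-th window by
$$\cC_k(u)=\int\phi_k\log|\sT|^{-2}d\theta,$$
and we put $\cC_k(t,n)=\cC_k(u(t)1_{x>n})$. By \eqref{eq:trace}, $0\le\cC_k\lesssim\gamma^{-2}$. The next lemma says that this
quantity is almost additive and is carried with the group velocity $\cos\theta$.

\begin{lemma}\label{lem:content}
\begin{enumerate}
\item[(i)] For every piece, $\cC_k(t,n_-)-\cC_k(t,n_+)=\cC_k(u(t)1_{(n_-,n_+]})+O(\gamma^{40})$.
\item[(ii)] Let $t,t'\in[0,T]$ with $|t'-t|\ge T^{0.99}$, and let $n'$ be quiet at time $t'$. If
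$$n'-n-(t'-t)\cos\theta\gtrsim\gamma^2|t'-t|\quad\text{on $\supp\phi_k$,}$$
then $\cC_k(t',n')\le\cC_k(t,n)+O(\gamma^{40})$.
\end{enumerate}
\end{lemma}
\begin{proof}
At a site $n$, we give a solution $g$ of $\cL g=\lambda g$ the coordinates $(g^+,g^-)$ defined by
$$(g_n,a_ng_{n+1})=g^+(1,\zeta)+g^-(1,\zeta^{-1}).$$
Wronskians are then $\zeta^{-1}-\zeta$ times determinants. Let $\sT_+$ and $\sT_-$ be the transmission coefficients of
$u1_{x>n}$ and $u1_{x\le n}$. The coordinates of $f_+$ and $f_-$ have the form
$\zeta^n\sT_+^{-1}(1,\rho_+)$ and $\zeta^{-n}\sT_-^{-1}(\rho_-,1)$, and
\begin{equation}\label{eq:TT}
\sT_+\sT_-/\sT=1-\rho_+\rho_-.
\end{equation}
Put $\omega=\rho_-/(1-\rho_+\rho_-)$. By \eqref{eq:green}, $\omega$ is an affine function of the entries of
$(\lambda-\cL)^{-1}$ at the sites $n$ and $n+1$, with coefficients $O(\gamma^{-2})$. The same is true of $\rho_\pm$, with
the two truncated states in place of $u$. Hence in the domain of \eqref{eq:dbar},
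\begin{equation}\label{eq:rho}
|\rho_\pm|+|\omega|\lesssim\gamma^{-3}y^{-1},\qquad
|\rho_\pm|+|\omega|\lesssim\gamma^{40}\quad\text{if $n$ is quiet and $y\ge\gamma^2$.}
\end{equation}
The second bound follows from the resolvent identity, because the free resolvent decays like $e^{-y|x-n|}$.
The region $y\le\gamma^2$ is negligible in \eqref{eq:dbar} whenever $|h|$ is bounded by a power of $T/y$. To prove (i), we apply
\eqref{eq:TT} to the state $u1_{x>n_-}$ at the site $n_+$, and we use \eqref{eq:dbar} with $h=\log(1-\rho_+\rho_-)$, together with
\eqref{eq:logT} and \eqref{eq:rho}.

To prove (ii), we mark the quantities at $(t',n')$ with a prime. Normalize $F_+$ so that its coordinates at $(t,n)$ are
$(1,\rho_+)$, and normalize $F_-$ so that $\det(F_+,F_-)=1$. Then $F_-$ has the coordinates $(\omega,1+\rho_+\omega)$ at $(t,n)$.
At $(t',n')$, the coordinates of $F_+$ and $F_-$ are $Q(1,\rho_+')$ and $Q^{-1}(\omega',1+\rho_+'\omega')$, where
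$$Q=\zeta^{n'-n}e^{(t'-t)(\zeta^{-1}-\zeta)/2}\sT_+/\sT_+'.$$
The solution $F_--\omega F_+$ has the coordinates $(0,1)$ at $(t,n)$ and $Q^{-1}(\tilde\omega,1+\rho_+'\tilde\omega)$ at
$(t',n')$, where $\tilde\omega=\omega'-Q^2\omega$. For $y=0$, the quantity $|g^+|^2-|g^-|^2$ is a multiple of the
Wronskian of $g$ and $\bar g$, so it is independent of $(t,n)$. Applying this to $F_+$ and to $F_--\omega F_+$, we get
$$|\sT_+|^2=|Q|^2|\sT_+'|^2,\qquad
|Q|^2=|1+\rho_+'\tilde\omega|^2-|\tilde\omega|^2\le1+2\Re(\rho_+'\tilde\omega),$$
since $|\rho_+'|\le1$. Therefore
$$\cC_k(t',n')-\cC_k(t,n)=\int\phi_k\log|Q|^2d\theta\le2\Re\int\phi_k\rho_+'(\omega'-Q^2\omega)d\theta.$$
By \eqref{eq:dbar} and \eqref{eq:rho}, the term with $\omega'$ is $O(\gamma^{40})$. If $c_2$ is small, our assumption and
\eqref{eq:logT} give
$$\log|Q|\le-\gamma^2T^{0.99}y/C+CT^{\frac12}/(\gamma y).$$
For $y\ge T^{-1/5}$, the right side is at most $-T^{3/4}$. For $y\le T^{-1/5}$, it is much smaller than $(\gamma/y)^4$, which is at least
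$T^{3/4}$. So the term with $Q^2\omega$ is negligible by \eqref{eq:dbar}.
\end{proof}

\begin{lemma}\label{lem:pieces}
For all $t\in[0,T]$ outside a set of measure $O(T^{0.992})$, every piece of $u(t)$ satisfies the hypotheses of Lemma
\ref{lem:struct} with $\sigma=O(\gamma)$.
\end{lemma}
\begin{proof}
First we treat the reflection coefficient. Fix two windows $k$ and $k'$ whose supports are at distance at least $\gamma$.
We may label them so that $\cos\theta\le c-\gamma^2/C$ on the first and $\cos\theta\ge c+\gamma^2/C$ on the second, for some $c$.
Suppose that at each of $N^2$ times, which are at least $T^{0.99}$ apart, there is a piece with
$\cC_k\ge\gamma^3$ and $\cC_{k'}\ge\gamma^3$. By the Erd\H{o}s--Szekeres theorem \cite{ES}, we can choose $N$ of these
times $t_1<\dots<t_N$, with pieces $(n_{i,-},n_{i,+}]$, so that $n_{i,-}-ct_i$ is monotone. If it increases, Lemma \ref{lem:content} gives
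$$\cC_k(t_{i+1},n_{i+1,-})\le\cC_k(t_i,n_{i,+})+O(\gamma^{40})\le\cC_k(t_i,n_{i,-})-\gamma^3/2.$$
If it decreases, we use the other window and go backward in time:
$$\cC_{k'}(t_i,n_{i,-})\le\cC_{k'}(t_{i+1},n_{i+1,+})+O(\gamma^{40})
\le\cC_{k'}(t_{i+1},n_{i+1,-})-\gamma^3/2.$$
In both cases $N\lesssim\gamma^{-5}$. There are $O(\gamma^{-2})$ pairs of windows. So outside a set of times of measure
$O(\gamma^{-12}T^{0.99})$, every piece has $\cC_k\le\gamma^3$ for all but $O(1)$ values of $k$. Since
$\int\phi_k|\sR|\lesssim\min(\gamma,(\gamma\cC_k)^{1/2})$, it follows that $\int|\sR|\lesssim\gamma$.

Next we treat the eigenvalues. Divide the eigenvalues $\lambda(\ka)$ of $\cL(t)$ with $|\ka|\ge\gamma/4$ into groups by cutting at
the gaps longer than $2T^{-1/5}$. Keep the groups that contain an eigenvalue with $|\ka|\ge\gamma/2$, and let $c=c(\ka)$ be the
speed of that eigenvalue. Each group is enclosed by a circle of radius at most $T^{-1/10}$ that stays at distance at least
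$T^{-1/5}$ from the spectrum. Let $\varphi_j(t)$ be the normalized eigenfunctions of the group, evolving by
$\dot\varphi=\mathcal B\varphi$. By \eqref{eq:green},
$$\Pi(t,n';n):=\sum_j\varphi_j(t,n')\varphi_j(0,n)
=\frac1{2\pi i}\oint\frac{\sT F_\pm(t,n')F_\mp(0,n)}{\zeta^{-1}-\zeta}d\lambda$$
for either choice of the signs. On the circle, $\log|\sT|\lesssim T^{0.7}$ by \eqref{eq:logT}, and the Volterra equations for
$f_\pm$ give $|f_\pm(n)|\lesssim|\zeta|^{\pm n}\exp(CT^{1/2}/\gamma)$. Hence
$$|\Pi(t,n';n)|\le e^{-\gamma|n'-n-ct|/8}\quad\text{if $|n'-n-ct|\ge T^{0.95}$.}$$
By the Combes--Thomas estimate, $\varphi_j(0)$ decays at a rate $\gtrsim\gamma$ away from the set
$\mathcal X=\{x:|u(0,x)|\ge\gamma^2/C\}$, which has $O(\gamma^{-4})$ elements. It follows that
\begin{equation}\label{eq:loc}
\sum_j\varphi_j(t,n')^2=\sum_n\Pi(t,n';n)^2\le T^{-1}\quad
\text{unless $\dist(n'-ct,\mathcal X)\le2T^{0.95}$.}
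\end{equation}

Now let $\lambda=\lambda(\ka)$ with $|\ka|\ge\gamma$ be an eigenvalue of a piece, and let $\varphi$ be its normalized
eigenfunction. Expressing $\varphi$ through the free resolvent, we see that it is $O(\gamma^{45})$ next to the quiet sites
$n_\pm$. So its restriction to the piece has norm close to $1$ and is an eigenfunction of $\cL(t)$ up to an error
$O(\gamma^{45})$. Consequently some group within $\gamma^2$ of $\lambda$ satisfies $\sum_j\varphi_j(t,n')^2\gtrsim\gamma^{203}$
at a site $n'$ of the piece. Suppose that the piece has two such eigenvalues at distance at least $\gamma$. Then the speeds $c$ and
$c'$ of the two groups differ by $\gtrsim\gamma$, and by \eqref{eq:loc}, $(c-c')t$ lies within $5T^{0.95}$ of
$\mathcal X-\mathcal X$. This happens only for a set of times of measure $O(\gamma^{-15}T^{0.95})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toda}]
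We may assume that $T$ is large. Divide the lattice into intervals of length $T$. Up to an error $O(e^{-T})$, the solution on
one of them for $0\le t\le T$ is determined by the data on a concentric interval of length $CT$. The value $\delta$ can be
reached only if these data have norm $\gtrsim\delta$, and this is the case for $O(\delta^{-2})$ intervals. We apply Lemma
\ref{lem:pieces} to each of the corresponding truncated data. The exceptional times have measure $O(\delta^{-2}T^{0.992})$, which is
$O(\delta T)$ if $\alpha_0$ is small.

Let $t$ be any other time and let $|u(t,x)|\ge\delta$. Choose a piece that contains the $\gamma^{-150}$-neighborhood of $x$,
and apply Lemma \ref{lem:struct} to it at an integer next to $x$. The first assertion gives $\ka^2\gtrsim\delta$. The second
gives an error $O(\gamma^{1/24}\delta^{-1-mA})$ for $|x'-x|\le A|\ka|^{-1}\log(1/\delta)$. If $\alpha_0$ is small depending only on
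$A$, this window lies in the piece and the error is less than $\delta^A/2$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:linear}}
\label{sec:linear}
For fixed $\ka$, the estimate is due to Mizumachi and Pego \cite{MP}; see \cite{HW} for small $\ka$. We give a
version of their argument that displays the dependence on $\ka$.

Let $\lambda=\lambda(\ka)$. The two maps
\begin{align*}
\mathsf M_0&:\quad b_n=\lambda-v_{2n-1}-v_{2n},\quad r_n=\log(v_{2n}v_{2n+1}),\\
\mathsf M_1&:\quad b_n=\lambda-v_{2n}-v_{2n+1},\quad r_n=\log(v_{2n+1}v_{2n+2})
\end{align*}
send solutions of $\dot v_j=v_j(v_{j+1}-v_{j-1})$ to solutions of the Toda lattice. Put
$f_n=\cosh\ka(n-\frac12-\xi)$. Then $v_{2n}=f_{n+1}/f_n$, $v_{2n+1}=f_n/f_{n+1}$ is such a solution, and its images are
$0$ and $S^0_{\ka,\xi}$. We linearize at this solution and denote the variations of $\log v$, $b$ and $r$ by $y$, $\hat b$ and
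$\hat r$. After eliminating $y_{2n+1}$, the linearized maps $\mathsf M_0'$ and $\mathsf M_1'$ read
\begin{gather}
\label{eq:M0}
f_nf_{n+1}y_{2n}-f_{n-1}f_ny_{2n-2}=-f_n^2\hat b_n-f_{n-1}f_n\hat r_{n-1},\\
\label{eq:M1}
\frac{y_{2n+2}}{f_{n+1}^2}-\frac{y_{2n}}{f_n^2}=\frac{\hat b_n}{f_nf_{n+1}}+\frac{\hat r_n}{f_{n+1}^2}.
\end{gather}
Summing \eqref{eq:M0} outward from $\xi$, we obtain a right inverse of $\mathsf M_0'$ with kernel $O(e^{-2\ka|n-n'|})$. The
null space of $\mathsf M_0'$ is spanned by $\pd_\xi\log v$. If $w=(\hat b,\hat r)$ is orthogonal to $H_0'(S^0)$, the right side of
\eqref{eq:M1} has sum zero. Summing from $+\infty$ for $n\ge\xi$ and from $-\infty$ for $n<\xi$, we then solve
$\mathsf M_1'y=w$ with a kernel that obeys the same bound. Both operators have norm $O_\ka(1)$ for $\|\cdot\|_*$.

The spaces $\cN_\xi$ are invariant under the linearized flow. Subtracting a multiple of $\pd_\ka S^0$, we may therefore assume
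that $w(0)\perp H_0'(S^0)$. Write $w(0)=\mathsf M_1'y(0)$ and let $y$ evolve by the linearized equation for $v$. Then
$w=\mathsf M_1'y$, and $w_0=\mathsf M_0'y$ solves $\dot w_0=Jw_0$. With $a=\ka/16$, the Fourier transform gives
$$\|w_0(t)\|_*\le e^{-(ac(\ka)-2\sinh(a/2))t}\|w_0(0)\|_*,$$
and the rate is $\gtrsim\ka^3$. Finally, $y(t)$ lies within $O_\ka(\|w_0(t)\|_*)$ of a multiple of $\pd_\xi\log v$, and
$\mathsf M_1'\pd_\xi\log v=\pd_\xi S^0$. This proves the lemma.\qed

\section{Proof of (P1)}
\label{sec:waves}
Let $\ka>0$ and $c=c(\ka)$. The profiles $r$ and $b$ of a solitary wave are determined by
$$r=\mathsf K*(V'(r)-r),\qquad
\widehat{\mathsf K}(k)=\frac{4\sin^2(k/2)}{c^2k^2-4\sin^2(k/2)},\qquad
b(y)=\frac1c\int_{y-\frac12}^{y+\frac12}V'(r).$$
We have $|2k^{-1}\sin\frac k2|\le\int_{-1/2}^{1/2}e^{x\Im k}dx$, with equality only for imaginary $k$. So the only poles of
$\widehat{\mathsf K}$ in $|\Im k|\le2\ka$ are the simple poles $\pm2i\ka$. We shift the contour past them, to $|\Im k|=3\ka$ for
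small $\ka$ and by a fixed amount for $\ka$ in a compact subset of $(0,\ka_*]$. This gives
$|\mathsf K(y)|\lesssim_\ka e^{-2\ka|y|}$.

Let $r^0$ be the Toda profile and $\mathsf A\phi=\mathsf K*((e^{r^0}-1)\phi)$. We claim that $I-\mathsf A$ is invertible on the even
functions in $L^2(\R)$, uniformly for $0<\ka\le\ka_*$. In the variable $\ka y$, the operators $\mathsf A$ are compact and depend
continuously on $\ka$. As $\ka\to0$, they converge in norm to $12(4-\pd^2)^{-1}\sech^2$ (\cite[Part I]{FP}), whose fixed points are the multiples
of the odd function $(\sech^2)'$. So it suffices to prove injectivity for $\ka>0$. An even fixed point $\phi$ of $\mathsf A$ is smooth and is
$O(e^{-\ka|y|})$. It defines a solution $w$ of $\dot w=\cA_\xi w$ that travels with speed $c$. Then $[w(t)]$ is periodic in $t$, so it
vanishes by Lemma \ref{lem:linear}. Hence $w$ is a linear combination of $\pd_\xi S^0$ and $\pd_\ka S^0+c'(\ka)t\,\pd_\xi S^0$. The second
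solution is excluded by periodicity and the first by parity. This proves the claim.

The operator $\mathsf A$ maps $L^2$ to $e^{-\ka|y|}L^\infty$, and it maps the latter space to $\mathcal Y=e^{-2\ka|y|}L^\infty$. Therefore
$(I-\mathsf A)^{-1}=I+\mathsf A+\mathsf A^2(I-\mathsf A)^{-1}$ has norm $O_\ka(1)$ on the even functions in $\mathcal Y$. The equation for
$\phi=r-r^0$ is
$$\phi=(I-\mathsf A)^{-1}\mathsf K*\bigl\{W'(r^0+\phi)+e^{r^0}(e^\phi-1-\phi)\bigr\}.$$
The expression in braces decays like $e^{-4\ka|y|}$, and $|W'(r^0)|\lesssim\eps\ka^{2p-2}e^{-4\ka|y|}$. The contraction principle gives an
even solution with $\|\phi\|_{\mathcal Y}\lesssim_\ka\eps\ka^{2p-2}$. Derivatives in $\ka$ are estimated by differentiating this equation
in the space $e^{-\frac74\ka|y|}L^\infty$, on which convolution with $\pd_\ka^j\mathsf K$ has norm $O_\ka(1)$. Derivatives in $\xi$ are estimated
by means of $c\,\pd_\xi S=JH'(S)$. Since $2p-2-m\ge p$ for large $p$, we obtain (P1). The case $\ka<0$ follows by reflection.\qed

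\end{document}
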